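\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\hlow}{h_{\mathrm{low}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The Optimal Evaluation Complexity of Black-box Regularized Least-Squares Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many residual evaluations are needed to find an $\epsilon$-critical point of a nonlinear least-squares objective plus a convex regularizer, when the residuals are a black box with an $L_J$-Lipschitz Jacobian. For $n$ variables, Liu, Lam and Roberts obtained the bound $\bigO(n^7\epsilon^{-2})$. We show that for every $n\ge 8$ and all small $\epsilon$ the optimal number is $\Theta(nL_J\Delta^{3/2}\epsilon^{-2})$, where $\Delta$ bounds the initial objective gap and the implied constants are absolute. The upper bound is attained by a deterministic Levenberg--Marquardt method with inexact subproblem solutions. The lower bound holds for all randomized algorithms with exact evaluations. Earlier lower bounds of this order require $n$ to grow at least like $\epsilon^{-2}$, whereas ours holds in fixed dimension. It also shows that gradient descent is optimal for smooth nonconvex minimization over $\R^n$ for each $n\ge 8$.
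\end{abstract}

\noindent\textbf{Key words.} derivative-free optimization; nonlinear least-squares; worst-case complexity; lower bounds

\smallskip
\noindent\textbf{MSC codes.} 65K05, 90C30, 90C56, 90C60

\section{Introduction}

In derivative-free optimization (DFO), the cost of a method is usually measured by the number of times it calls the black box. This paper determines the worst-case value of that cost for the problem
\begin{equation}\label{eq:prob}
 \min_{x\in\R^n}\ \Phi(x):=f(x)+h(x),\qquad f(x):=\tfrac12\norm{r(x)}^2 .
\end{equation}
The residual map $r:\R^n\to\R^m$ can be evaluated, but its Jacobian $J$ cannot. The regularizer $h$ is known, convex and possibly nonsmooth.

Liu, Lam and Roberts \cite{LLR} introduced the trust-region method DFO-LSR for \eqref{eq:prob}. They proved that it converges globally and that it reaches an $\epsilon$-critical point within $\bigO(\kappa_H\kappa_d^2\,n\,\epsilon^{-2})$ evaluations of $r$. Here $\kappa_H$ bounds the model Hessians and $\kappa_d$ is an interpolation error constant. Their estimates of these constants give $\bigO(n^7\epsilon^{-2})$ evaluations, or $\bigO(n^4\epsilon^{-2})$ under a more favorable convention on the interpolation geometry. We ask how far this bound can be lowered. Since DFO problems usually have few variables, the regime of most interest is fixed $n$ and $\epsilon\to0$.

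\subsection{Existing Works}

DFO-LSR builds on the composite trust-region methods of \cite{GYY,GJV} and on the derivative-free Gauss--Newton method \cite{CR}. The dependence on $n$ has since been improved by using finite differences with a small sampling radius. This gives $\bigO(n\epsilon^{-2})$ evaluations for smooth objectives \cite{Gra,CS}, and Davar and Grapiglia \cite{DG} obtained the same order for the composition of a Lipschitz convex function with a smooth map. Applied to \eqref{eq:prob} through the map $x\mapsto(f(x),x)$, their bound has a leading constant that grows with $\norm{J}^2$ and with the Lipschitz constant of $h$. For interpolation methods in the style of Powell, see \cite{CS,CSS}. Levenberg--Marquardt methods with exact Jacobians are analyzed in \cite{ABO,MOT1,MOT2}.

Matching lower bounds are known when the dimension is large. Let $f$ have an $L$-Lipschitz gradient and initial gap $\Delta$, and put $Q=L\Delta\epsilon^{-2}$. Carmon, Duchi, Hinder and Sidford \cite{CDHS} showed that $\Omega(Q)$ derivative evaluations are necessary. Their construction needs $n\gtrsim Q$ for deterministic algorithms and $n\gtrsim Q^2\log Q$ for randomized ones. The result closest to ours is due to Xia and Yuan \cite[Theorem 2.3]{XY}, who showed that $\Omega(nQ)$ exact function values are necessary when $n\gtrsim Q\log Q$.

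In low dimension these bounds can fail. With function values, the optimal cost is $\Theta(\log Q)$ for $n=1$ \cite{CBS} and $\Theta(\sqrt Q)$ for $n=2$ \cite{HZ}. On a cube, the exponent of $\epsilon^{-1}$ is below $2$ in every fixed dimension \cite{Vav,BM}. On $\R^n$ with fixed $n\ge3$ and access to function values, the best lower bound we know of is the two-dimensional one, of order $\sqrt Q$; see the tables in \cite{ZSS}. Hollender and Zampetakis \cite{HZ} pose the complexity in fixed dimension $n\ge 3$ as an open problem. Xia and Yuan \cite{XY} ask whether linear dependence on $\Delta$ becomes optimal above some dimension threshold.

\subsection{Contributions}

Let $L_J$ be a Lipschitz constant of $J$, and let $\Delta$ bound $\Phi(x_0)-\inf h$. Our main result, Theorem~\ref{thm:main}, states that for every $n\ge8$ and all small $\epsilon$ the optimal number of evaluations of $r$ is
\begin{equation}\label{eq:rate}
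 \Theta\bigl(n\,L_J\,\Delta^{3/2}\,\epsilon^{-2}\bigr),
\end{equation}
with absolute implied constants. It has two parts.
\begin{itemize}
\item \emph{Upper bound.} For every $n$, Algorithm~\ref{alg:lm} converges globally and achieves \eqref{eq:rate}, for the criticality measure of \cite{LLR}. It solves its subproblems inexactly and is not given $\epsilon$. The order $n\epsilon^{-2}$ was already known, as described above. The gain is that $\norm{J}$ and the Lipschitz constant of $h$ do not appear in the leading term, which is what makes the bound sharp.
\item \emph{Lower bound.} For every $n\ge8$, no randomized algorithm improves on \eqref{eq:rate}, even when $h=0$ and $m=1$. This is the main new ingredient.
\end{itemize}
For general smooth $f$, the same construction gives the lower bounds $\Omega(nQ)$ for function values and $\Omega(Q)$ for derivatives of all orders (Corollary~\ref{cor:smooth}). For this function class, the dimension requirements of \cite{XY} and \cite{CDHS} are thus replaced by $n\ge8$. This settles the unconstrained problem of \cite{HZ} in all but five dimensions. It also answers the question of \cite{XY} in the case of exact values with no cap on $\norm{\nabla f}$.

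Several ideas come from earlier work. Hiding a random path, with one coordinate serving as a clock, is standard in lower bounds for local search \cite{Ald,Zha}. Smooth valleys whose surroundings drain back toward the start appear in \cite{Vav,BM,HZ}. A well with a moving center, whose values reduce to linear measurements of a hidden direction, is used in \cite{XY}. To our knowledge, the nested walls of Section~\ref{sec:hard} and the argument of Section~\ref{sec:lower} that exploits them are new.

\paragraph{Structure of paper.}
Section~\ref{sec:alg} presents the algorithm and Section~\ref{sec:conv} analyzes it. Section~\ref{sec:hard} constructs the hard objectives, and Section~\ref{sec:lower} proves the lower bound for them. Section~\ref{sec:ls} transfers this bound to \eqref{eq:prob} and proves the main theorem.

\paragraph{Notation.}
Vector norms are Euclidean and matrix norms are operator norms. We write $B(x,\rho)$ for a closed ball and $s_+=\max\{s,0\}$.

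\section{Algorithmic Framework}\label{sec:alg}

\subsection{Criticality Measure}

As in \cite{LLR}, we measure criticality at $x\in\dom h$ by
\[
 \Psi_1(x):=h(x)-\min_{\norm{s}\le1}\bigl\{\nabla f(x)^Ts+h(x+s)\bigr\}.
\]
If $h=0$, then $\Psi_1(x)=\norm{\nabla f(x)}$. We call $x$ \emph{$\epsilon$-critical} if $\Psi_1(x)\le\epsilon$.

\begin{lemma}\label{lem:psi}
If $x,x'\in\dom h$ and $\xi\in\partial h(x')$, then
\[
 \Psi_1(x)\le\norm{\nabla f(x)+\xi}+h(x)-h(x')+\xi^T(x'-x).
\]
\end{lemma}
\begin{proof}
Insert $h(x+s)\ge h(x')+\xi^T(x+s-x')$ into the definition of $\Psi_1$.
\end{proof}

\subsection{Main Algorithm}

Let $J[x,\delta]$ be the forward-difference Jacobian of $r$ at $x$ with step $\delta/\sqrt n$ along each coordinate. At iteration $k$ we set $J_k=J[x_k,\delta_k]$ and approximately minimize
\begin{equation}\label{eq:sub}
 m_k(x_k+s)+\tfrac{\lambda_k}{2}\norm{s}^2,\qquad
 m_k(x_k+s):=\tfrac12\norm{r(x_k)+J_ks}^2+h(x_k+s).
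\end{equation}
Algorithm~\ref{alg:lm} keeps the safety phase of \cite{CR,LLR}, which discards very short steps. Its second acceptance test makes $\lambda_k$ respond to changes in the Jacobian.

\begin{algorithm}[ht]
\caption{A derivative-free Levenberg--Marquardt method for \eqref{eq:prob}.}\label{alg:lm}
\begin{algorithmic}[1]
\Require $x_0\in\dom h$, $\lambda_0>0$ and $\delta_0\in(0,1]$.
\For{$k=0,1,2,\dots$}
\State Set $\delta_k=\delta_0/(k+1)$ and $J_k=J[x_k,\delta_k]$.
\State Find $x_k^+=x_k+s_k$ and $\xi_k\in\partial h(x_k^+)$ such that, with $\hat r_k=r(x_k)+J_ks_k$ and $g_k=J_k^T\hat r_k+\xi_k$,
\begin{equation}\label{eq:inexact}
 \norm{g_k+\lambda_ks_k}\le\tfrac14\lambda_k\max\{\norm{s_k},\delta_k\}.
\end{equation}
\If{$\norm{s_k}<\delta_k$}
\State \underline{Safety Phase}: set $x_{k+1}=x_k$ and $\lambda_{k+1}=\lambda_k$.
\Else
\State Evaluate $r(x_k^+)$ and $J_k^+=J[x_k^+,\delta_k]$, and test whether
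\begin{equation}\label{eq:tests}
 \Phi(x_k^+)\le\Phi(x_k)-\tfrac14\lambda_k\norm{s_k}^2
 \quad\text{and}\quad
 \norm{(J_k^+-J_k)^Tr(x_k^+)}\le\lambda_k\norm{s_k}.
\end{equation}
\State \underline{Successful Phase}: if both hold, set $x_{k+1}=x_k^+$ and $\lambda_{k+1}=\max\{\lambda_k/2,\lambda_0\}$.
\State \underline{Unsuccessful Phase}: otherwise, set $x_{k+1}=x_k$ and $\lambda_{k+1}=2\lambda_k$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

After the initial evaluation of $r(x_0)$, each iteration uses at most $2n+1$ evaluations.

\begin{remark}
Condition \eqref{eq:inexact} needs only the proximal operator of $h$. Let $q$ be the quadratic part of \eqref{eq:sub}, viewed as a function of $v=x_k+s$, and put $L=\norm{J_k}^2+\lambda_k$. The proximal gradient step $v^+=\operatorname{prox}_{h/L}(v-\nabla q(v)/L)$ yields $\xi=L(v-v^+)-\nabla q(v)\in\partial h(v^+)$ with $\norm{\nabla q(v^+)+\xi}\le L\norm{v-v^+}$. The map $v\mapsto v^+$ is a contraction, so \eqref{eq:inexact} holds after finitely many steps.
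\end{remark}

\section{Convergence and Complexity Analysis}\label{sec:conv}

We make the following assumptions throughout this section.

\begin{assumption}\label{ass:h}
The function $h:\R^n\to\R\cup\{\infty\}$ is proper, closed and convex. It is bounded below by $\hlow$ and is $L_h$-Lipschitz on $\dom h$.
\end{assumption}

\begin{assumption}\label{ass:r}
The map $r$ is continuously differentiable, with $L_J$-Lipschitz Jacobian, on a convex set containing all points at which it is evaluated. Moreover $\norm{J(x_k)}\le J_{\max}$ for all $k$.
\end{assumption}

Let $\Delta>0$ satisfy $\Phi(x_0)-\hlow\le\Delta$, and let $r_{\max}\in(0,\infty]$ bound $\norm{r}$ at the evaluated points. Define
\begin{gather*}
 R:=\min\{r_{\max},2\sqrt{2\Delta}\},\qquad \bar\lambda:=\max\{\lambda_0,4L_JR\},\qquad G:=J_{\max}+L_J,\\
 M:=L_JR+2G^2+\tfrac52\bar\lambda+L_h+GR .
\end{gather*}
Since $\Phi(x_k)$ is nonincreasing, $\norm{r(x_k)}\le R$ for all $k$. Each column of $J[x,\delta]-J(x)$ has norm at most $L_J\delta/(2\sqrt n)$, so
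\begin{equation}\label{eq:fd}
 \norm{J[x,\delta]-J(x)}\le\tfrac12L_J\delta .
\end{equation}
In particular, $\norm{J_k}\le G$.

\subsection{Global Convergence Analysis}

\begin{lemma}\label{lem:model}
If the safety phase is not called at iteration $k$, then
\[
 \norm{r(x_k^+)-\hat r_k}\le L_J\norm{s_k}^2,\quad
 \norm{J_k^+-J_k}\le2L_J\norm{s_k},\quad
 m_k(x_k^+)\le\Phi(x_k)-\tfrac34\lambda_k\norm{s_k}^2 .
\]
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{eq:fd}, the Lipschitz continuity of $J$ and $\delta_k\le\norm{s_k}$. Since $m_k$ is convex and $g_k\in\partial m_k(x_k^+)$, we have $\Phi(x_k)=m_k(x_k)\ge m_k(x_k^+)-g_k^Ts_k$. Finally, \eqref{eq:inexact} gives $-g_k^Ts_k\ge\frac34\lambda_k\norm{s_k}^2$.
\end{proof}

Because $m_k\ge\hlow$, the last bound shows that $r$ is only evaluated within distance $\delta_0+\sqrt{4\Delta/(3\lambda_0)}$ of an iterate. Hence Assumption~\ref{ass:r} follows from the smoothness assumption of \cite{LLR}, with this distance as the maximum trust-region radius.

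The next lemma shows that damping proportional to $L_J\norm{r}$ suffices, as it does with exact Jacobians \cite{MOT1,MOT2}.

\begin{lemma}\label{lem:lambda}
If $\lambda_k\ge2L_JR$, then iteration $k$ is not unsuccessful. Hence $\lambda_0\le\lambda_k\le\bar\lambda$ for all $k$.
\end{lemma}
\begin{proof}
Suppose the safety phase is not called. We first show that $\norm{r(x_k^+)}\le R$. This is clear if $R=r_{\max}$. Otherwise $R^2=8\Delta$. Lemma~\ref{lem:model} then gives $\norm{\hat r_k}\le\sqrt{2\Delta}=R/2$ and $\norm{r(x_k^+)-\hat r_k}\le4L_J\Delta/(3\lambda_k)\le R/12$, which proves the claim. Consequently
\[
 \Phi(x_k^+)-m_k(x_k^+)\le r(x_k^+)^T\bigl(r(x_k^+)-\hat r_k\bigr)\le L_JR\norm{s_k}^2\le\tfrac12\lambda_k\norm{s_k}^2 .
\]
Also $\norm{(J_k^+-J_k)^Tr(x_k^+)}\le2L_JR\norm{s_k}$. With Lemma~\ref{lem:model}, both tests in \eqref{eq:tests} hold.
\end{proof}

\begin{lemma}\label{lem:crit}
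If the safety phase is called at iteration $k$, then $\Psi_1(x_k)\le M\delta_k$. If iteration $k$ is successful, then
\begin{equation}\label{eq:succ}
 \Psi_1(x_{k+1})\le\tfrac94\lambda_k\norm{s_k}+GL_J\norm{s_k}^2+\tfrac12L_JR\,\delta_k .
\end{equation}
\end{lemma}
\begin{proof}
In a safety iteration, $\norm{s_k}<\delta_k$ and $\norm{g_k}\le\frac54\bar\lambda\delta_k$. Therefore the vector
\[
 \nabla f(x_k)+\xi_k=(J(x_k)-J_k)^Tr(x_k)-J_k^TJ_ks_k+g_k
\]
has norm at most $M_1\delta_k$, where $M_1=\frac12L_JR+G^2+\frac54\bar\lambda$. In particular $\norm{\xi_k}\le GR+M_1$. Lemma~\ref{lem:psi} with $x'=x_k^+$ gives $\Psi_1(x_k)\le(2M_1+L_h+GR)\delta_k=M\delta_k$.

In a successful iteration, write
\[
 \nabla f(x_k^+)+\xi_k=(J(x_k^+)-J_k^+)^Tr(x_k^+)+(J_k^+-J_k)^Tr(x_k^+)+J_k^T(r(x_k^+)-\hat r_k)+g_k .
\]
The four terms have norms at most $\frac12L_JR\delta_k$, $\lambda_k\norm{s_k}$, $GL_J\norm{s_k}^2$ and $\frac54\lambda_k\norm{s_k}$. Now apply Lemma~\ref{lem:psi} with $x=x'=x_k^+$.
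\end{proof}

\begin{theorem}\label{thm:conv}
Suppose Assumptions~\ref{ass:h} and~\ref{ass:r} hold. Then $\lim_{k\to\infty}\Psi_1(x_k)=0$.
\end{theorem}
\begin{proof}
By \eqref{eq:tests}, the sum of $\norm{s_k}^2$ over successful iterations is finite. If there are infinitely many of them, \eqref{eq:succ} gives the result, since $x_k$ changes only at these iterations. If there are finitely many, Lemma~\ref{lem:lambda} allows only finitely many unsuccessful iterations. Then $\Psi_1(x_k)\le M\delta_k$ for all large $k$.
\end{proof}

\subsection{Worst-Case Complexity}

\begin{theorem}\label{thm:upper}
Suppose Assumptions~\ref{ass:h} and~\ref{ass:r} hold, and let $k_\epsilon$ be the first $k$ with $\Psi_1(x_k)\le\epsilon$. Then
\[
 k_\epsilon\le\frac{72\,\bar\lambda\Delta}{\epsilon^2}+\frac{\kappa}{\epsilon}+\log_2\frac{2\bar\lambda}{\lambda_0},
 \qquad \kappa:=M\delta_0+\frac{40\,GL_J\Delta}{\lambda_0},
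\]
and $x_{k_\epsilon}$ is reached with at most $1+(2n+1)k_\epsilon$ evaluations of $r$. In particular, for any $\lambda_0\le4L_JR$ the leading term of the bound on $k_\epsilon$ is $288\,L_JR\Delta\,\epsilon^{-2}$.
\end{theorem}
\begin{proof}
Let $k_0=\lfloor M\delta_0/\epsilon\rfloor$, and consider the iterations $k_0\le k\le k_\epsilon-2$. For these, $M\delta_k<\epsilon$, while $\Psi_1(x_k)$ and $\Psi_1(x_{k+1})$ both exceed $\epsilon$. By Lemma~\ref{lem:crit}, none is a safety iteration. Let $S$ of them be successful and $U$ unsuccessful.

Since $M\ge11L_JR$, the last term in \eqref{eq:succ} is at most $\epsilon/22$. As $\frac34+\frac15+\frac1{22}<1$, each successful iteration has $\lambda_k\norm{s_k}>\epsilon/3$ or $GL_J\norm{s_k}^2>\epsilon/5$. It therefore decreases $\Phi$ by at least $\epsilon^2/(36\bar\lambda)$ or by at least $\lambda_0\epsilon/(20GL_J)$. The total decrease is at most $\Delta$, so
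\[
 S\le\frac{36\bar\lambda\Delta}{\epsilon^2}+\frac{20GL_J\Delta}{\lambda_0\epsilon}.
\]
The updates of $\lambda_k$ and Lemma~\ref{lem:lambda} give $U\le S+\log_2(\bar\lambda/\lambda_0)$. The result follows from $k_\epsilon\le k_0+1+S+U$.
\end{proof}

\section{A Family of Hard Objectives}\label{sec:hard}

From now on $n\ge8$ and $d=n-1$. We write points as $(y,z)\in\R^d\times\R$ and think of $z$ as time. Dots denote derivatives in $z$.

The objective has a narrow valley around a random curve $y=\gamma_0(z)$, along which it decreases at unit rate. Outside the valley it increases with $z$, so descent leads back in time and then into the valley. To stop an algorithm from jumping ahead, the valley needs high walls. However, a smooth wall of height $H$ has thickness of order at least $\sqrt H$, and in low dimension a thick wall is easy to find.

We therefore use nested walls. The wall of level $j$ has height of order $T_{j+1}$ and encloses a flat room of radius $\ell_j$. The much smaller room of level $j-1$ is placed at random inside it. Once every $T_j$ units of time, the room of level $j$ moves. Before it does, its floor is raised everywhere except in the smaller room. The move is thus invisible to an algorithm that has not found the smaller room.

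\subsection{Scales}

Fix a $C^\infty$ function $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$ and $\theta'>0$ on $(0,1)$. Put $\psi(s)=\theta(2-s)$, so that $\psi$ decreases from $1$ to $0$ on $[1,2]$. Fix also a convex $C^\infty$ function $\zeta$ with $\zeta(s)=0$ for $s\le-1$ and $\zeta(s)=s$ for $s\ge1$. Then $0\le\zeta'\le1$ and $s_+\le\zeta(s)\le s_++1$.

Let $T_0\ge2$ be a power of two, and let $T_{j+1}$ be the smallest power of two that is at least $T_j^{5/4}$. Define
\begin{align*}
 \ell_0&=8, & w_0&=T_0/2, & q_0&=2(32\ell_0/\ell_1)^{3/7},\\
 \ell_j&=T_j^{0.79}, & w_j&=T_j^{0.99}, & q_j&=32\ell_j/\ell_{j+1}\qquad(j\ge1).
\end{align*}

\begin{lemma}\label{lem:scales}
If $T_0$ is large enough, then:
\begin{enumerate}
\item[(a)] $8\ell_j\le\ell_{j+1}\le w_j\le T_j\le w_{j+1}$ for all $j\ge0$;
\item[(b)] $\sum_{j\ge1}w_j/T_j\le1/72$ and $\norm{\theta'}_\infty\sum_{j\ge0}\ell_{j+1}/w_j\le1/10$;
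\item[(c)] $\sum_{j\ge1}T_{j+1}/\ell_{j-1}^2<\infty$;
\item[(d)] $q_j\le1/2$ for all $j\ge0$, and $\sum_{j\ge0}T_{j+1}q_j^7\le1/140$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T_j^{1.25}\le T_{j+1}\le2T_j^{1.25}$, and hence $T_j^{0.9875}\le\ell_{j+1}\le2T_j^{0.9875}$. This gives (a) for large $T_0$. It also gives
\[
 \frac{\ell_{j+1}}{w_j}=\bigO(T_j^{-0.0025}),\qquad
 \frac{T_{j+2}}{\ell_j^2}=\bigO(T_j^{1.5625-1.58}),\qquad
 T_{j+1}q_j^7=\bigO(T_j^{1.25-1.3825}),
\]
where the second estimate is for $j\ge1$. Since $T_j\ge2^jT_0$, for each $a>0$ the sum $\sum_jT_j^{-a}$ is finite and tends to $0$ as $T_0\to\infty$. This proves (b)--(d).
\end{proof}

We fix such a $T_0$. By (a) and (b), $T_{j+1}\ge72T_j$. Below, $C$ denotes constants that depend only on $\theta$, $\zeta$ and $T_0$, and so are absolute.

\subsection{Construction}

Let $u_{j,0}=0$, and let the vectors $u_{j,i}\in\R^d$, for $j\ge0$ and $i\ge1$, be independent. For $j=0$ they are uniform on the unit sphere, and for $j\ge1$ they are uniform in the unit ball. Put $\tau_{j,i}=(i-\frac12)T_j$ and
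\[
 c_j(z)=\frac{\ell_{j+1}}{8}\sum_{i\ge1}\theta\Bigl(\frac{z-\tau_{j,i}+w_j}{2w_j}\Bigr)(u_{j,i}-u_{j,i-1}),
 \qquad \gamma_j(z)=\sum_{l\ge j}c_l(z).
\]
Thus $8c_j/\ell_{j+1}$ moves along the segment from $u_{j,i-1}$ to $u_{j,i}$ while $|z-\tau_{j,i}|\le w_j$, and is constant between these intervals. Both sums are locally finite, and $\gamma_j(z)=0$ for $z\le0$. Lemma~\ref{lem:scales}(a,b) gives
\begin{equation}\label{eq:speed}
 \sum_{l\ge0}\norm{\dot c_l}\le\frac1{80},\qquad
 \sum_{l\ge j}\norm{\ddot c_l}\le\frac{C}{w_j},\qquad
 \norm{\gamma_i-\gamma_j}\le\frac{\ell_j}{4}\quad(i\le j).
\end{equation}
In particular,
\begin{equation}\label{eq:nest}
 B(\gamma_i(z),2\ell_i)\subset B(\gamma_j(z),\ell_j)\qquad(i<j).
\end{equation}
Define $P_j(y,z)=\psi(\norm{y-\gamma_j(z)}/\ell_j)$. By \eqref{eq:nest}, $P_{j-1}\le P_j$.

We now define the walls $W_j$. Set $W_0=P_0$. For $j\ge1$, the \emph{windows} of level $j$ are the disjoint intervals $|z-\tau_{j,i}|\le2w_j$, $i\ge1$. Outside them we set $W_j=P_j$. Inside a window we put $\sigma=(z-\tau_{j,i})/w_j$ and use three phases.
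\begin{itemize}
\item \emph{Closing} ($-2\le\sigma\le-1$): $W_j=(1-\mu)P_j+\mu P_{j-1}$, where $\mu=\theta(\sigma+2)$.
\item \emph{Travel} ($-1\le\sigma\le1$): $W_j=P_{j-1}$.
\item \emph{Opening} ($1\le\sigma\le2$): with $\mu=\theta(\sigma-1)$,
\[
 W_j=\psi\left(\frac{\norm{y-(1-\mu)\gamma_{j-1}(z)-\mu\gamma_j(z)}}{(1-\mu)\ell_{j-1}+\mu\ell_j}\right).
\]
\end{itemize}
Each $W_j$ is $C^\infty$ and takes values in $[0,1]$. By \eqref{eq:nest} and the triangle inequality,
\begin{equation}\label{eq:support}
 W_i(y,z)=0\qquad\text{if }i\le j\text{ and }\norm{y-\gamma_j(z)}\ge2\ell_j .
\end{equation}

The heights of the walls are deterministic. Let
\[
 A_0(z)=\zeta(z),\qquad A_j(z)=T_j\bigl(\lfloor z_+/T_j+\tfrac12\rfloor-1\bigr)\quad(j\ge1),\qquad a_j=A_j-A_{j+1}.
\]
For $j\ge1$, the function $A_j$ is constant apart from jumps at the times $\tau_{j,i}$, and $z_+-\frac32T_j<A_j\le z_+-\frac12T_j$. Hence
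\begin{equation}\label{eq:heights}
 T_{j+1}/4\le a_j\le2T_{j+1}\qquad(j\ge0).
\end{equation}

Finally, for an integer $K\ge1$, put $T=KT_0$ and
\begin{equation}\label{eq:F}
 F(y,z)=-z+2\sum_{j\ge0}a_j(z)\bigl(1-W_j(y,z)\bigr)+V(y,z)+2\zeta(z-T-1),
\end{equation}
where $V(y,z)=\zeta(\norm{y}-2-\zeta(z))$. The term $V$ guides descent to the start of the valley. The last term ends the valley near time $T$.

\subsection{Smoothness and Stationary Points}

The statements in this subsection hold for every realization of the vectors $u_{j,i}$. By a \emph{bump} we mean one of the functions $P_j$, or a function $W_j$ during an opening phase. Each bump has the form $\psi(\norm{y-\gamma(z)}/\rho(z))$. When $y\ne\gamma_0(z)$, we write $e=(y-\gamma_0(z))/\norm{y-\gamma_0(z)}$.

\begin{lemma}\label{lem:bump}
A bump $P$ of radius $\rho$ satisfies $\norm{\nabla P}\le C/\rho$ and $\norm{\nabla^2P}\le C/\rho^2$. If $Z$ is either $1-P$ or $V$, then $|\partial_zZ|\le\norm{\nabla_yZ}$. Moreover, either $\nabla_yZ=0$, or $y\ne\gamma_0(z)$ and
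\begin{equation}\label{eq:angle}
 \norm{\nabla_yZ}\le2\,e^T\nabla_yZ .
\end{equation}
\end{lemma}
\begin{proof}
The center and radius of every bump satisfy
\begin{equation}\label{eq:adm}
 \norm{\gamma-\gamma_0}\le\rho/4,\qquad \norm{\dot\gamma}+2|\dot\rho|\le1,\qquad \norm{\ddot\gamma}+|\ddot\rho|\le C/\rho .
\end{equation}
For $P_j$ this follows from \eqref{eq:speed} and $\ell_j\le w_j$. In an opening phase of level $j$, the first inequality is a convex combination of those for $P_{j-1}$ and $P_j$. For the other two, write $\gamma=\gamma_j+(1-\mu)c_{j-1}$ and note that $\norm{c_{j-1}}\le\ell_j/8$. Then \eqref{eq:speed} and Lemma~\ref{lem:scales}(a,b) give $\norm{\dot\gamma}\le1/40$, $|\dot\rho|\le1/10$ and $\norm{\ddot\gamma}+|\ddot\rho|\le C/w_{j-1}\le C/\rho$.

Put $\omega=(y-\gamma(z))/\rho(z)$. The function $\omega\mapsto\psi(\norm{\omega})$ has gradient and Hessian bounded by $C$, and both vanish unless $1\le\norm{\omega}\le2$. In that region, \eqref{eq:adm} bounds the first and second derivatives of $\omega$ with respect to $(y,z)$ by $C/\rho$ and $C/\rho^2$. This proves the first claim. The chain rule also gives $|\partial_zP|\le(\norm{\dot\gamma}+2|\dot\rho|)\norm{\nabla_yP}\le\norm{\nabla_yP}$, and $|\partial_zV|=\zeta'(z)\norm{\nabla_yV}\le\norm{\nabla_yV}$.

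If $\nabla_y(1-P)\ne0$, it is a positive multiple of $v=y-\gamma$, and $\norm{v}\ge\rho\ge4\norm{\gamma-\gamma_0}$. If $\nabla_yV\ne0$, it is a positive multiple of $v=y$, and $\norm{v}\ge1+\zeta(z)\ge4\norm{\gamma_0}$ because $\norm{\gamma_0(z)}\le z_+/80$. In both cases $y-\gamma_0=v+p$ with $\norm{p}\le\norm{v}/4$. Hence $v^T(v+p)\ge\frac34\norm{v}^2\ge\frac35\norm{v}\norm{v+p}$, which gives \eqref{eq:angle}.
\end{proof}

\begin{lemma}\label{lem:smooth}
The function $F$ is $C^\infty$, with $F(0)=0$ and $F\ge-2T$. There is an absolute constant $L_*$ such that $\norm{\nabla^2F}\le L_*$ on $\R^n$.
\end{lemma}
\begin{proof}
On a compact set we have $\gamma_j=0$ and $W_j=1$ for all large $j$, so the sum in \eqref{eq:F} is locally finite. It can be rearranged as
\[
 A_0(1-W_0)+\sum_{j\ge1}A_j(W_{j-1}-W_j).
\]
Consider a jump time $\tau_{j,i}$ of $A_j$. Near it, $W_j=P_{j-1}$, since level $j$ is in its travel phase. Also $W_{j-1}=P_{j-1}$ near it. This is the definition when $j=1$. When $j\ge2$, it holds because $\tau_{j,i}$ is a multiple of $T_{j-1}$ and so lies outside all windows of level $j-1$. Thus $W_{j-1}-W_j$ vanishes near the jump. It follows that $F$ is $C^\infty$, and that it may be differentiated by treating $A_1,A_2,\dots$ as constants.

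For $j\ge1$, Lemma~\ref{lem:bump} gives $\norm{\nabla^2W_j}\le C/\ell_{j-1}^2$. In a closing phase we also use $|\dot\mu|\le C/w_j$, $|\ddot\mu|\le C/w_j^2$ and $w_j\ge\ell_{j-1}$. By \eqref{eq:heights} and Lemma~\ref{lem:scales}(c), the terms $j\ge1$ in \eqref{eq:F} contribute at most $C\sum_{j\ge1}T_{j+1}/\ell_{j-1}^2\le C$ to $\norm{\nabla^2F}$. The term $j=0$ contributes at most $CT_1$. The Hessian of $V$ is bounded because $V=0$ for $\norm{y}\le1$, and the last term has a bounded second derivative.

At the origin every $W_j$ equals $1$ and the other terms vanish, so $F(0)=0$. Finally, $F\ge-z+2(z-T-1)_+\ge-T-1\ge-2T$.
\end{proof}

\begin{lemma}\label{lem:stat}
There is an absolute constant $\epsilon_*>0$ such that $\norm{\nabla F(y,z)}\le\epsilon_*$ implies $z\ge T$ and $\norm{y-\gamma_0(z)}\le2\ell_0$.
\end{lemma}
\begin{proof}
Let $C_1=4T_2\norm{\theta'}_\infty/w_1$, and choose $\eta\in(0,1/8]$ with $(2+C_1)\eta\le1/2$. Define
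\[
 \beta=\min\{|\psi'(s)|:\eta\le\psi(s)\le1-\eta\}>0,\qquad \epsilon_*=\min\{\beta/3,\,1/10\}.
\]
Suppose $\norm{\nabla F(y,z)}\le\epsilon_*$. The part of $F$ that depends on $y$ is a nonnegative combination of the functions $Z$ from Lemma~\ref{lem:bump}, with coefficients depending only on $z$. Let $S$ be the same combination of the norms $\norm{\nabla_yZ}$. By \eqref{eq:angle}, either $S=0$ or $S\le2e^T\nabla_yF$. Hence $S\le2\epsilon_*$.

Differentiating in $z$ gives
\begin{equation}\label{eq:dz}
 \partial_zF=-1+2\zeta'(z)(1-P_0)+2\zeta'(z-T-1)+H+E .
\end{equation}
Here $E$ collects the derivatives $\partial_zZ$, so $|E|\le S\le1/5$. The term $H$ is the sum of $2a_j\dot\mu\,(P_j-P_{j-1})$ over the levels $j$ in a closing phase, so $H\ge0$.

Put $s=\norm{y-\gamma_0(z)}/\ell_0$. The term $j=0$ and \eqref{eq:heights} give $|\psi'(s)|\le2a_0|\psi'(s)|/\ell_0\le S<\beta$. Therefore $P_0<\eta$ or $P_0>1-\eta$.

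Suppose $P_0<\eta$. If $z\ge1$, then \eqref{eq:dz} gives $\partial_zF\ge1-2\eta-1/5>\epsilon_*$, a contradiction. If $z<1$, then $\norm{y}\ge\ell_0-\norm{\gamma_0(z)}>7$. In that case $S\ge\norm{\nabla_yV}=1$, again a contradiction.

Hence $P_0>1-\eta$, and so $\norm{y-\gamma_0(z)}\le2\ell_0$. By \eqref{eq:nest}, $P_j=1$ for all $j\ge1$. Only level $1$ can then contribute to $H$, and $H\le C_1\eta$. If $z<T$, then \eqref{eq:dz} gives $\partial_zF\le-1+(2+C_1)\eta+1/5<-\epsilon_*$. Thus $z\ge T$.
\end{proof}

\section{Lower Complexity Bound}\label{sec:lower}

An \emph{algorithm} chooses points of $\R^n$ one at a time. Each point is a measurable function of a random seed and of the oracle's earlier answers. An output counts as one more chosen point. The \emph{value oracle} returns the exact function value. The \emph{derivative oracle} returns the value and all derivatives.

We will cut the time axis at a point $t$, reveal everything before the cut, and show that crossing it requires many points shortly after $t$. A covering argument then shows that a short run cannot afford this at most cuts.

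\subsection{Information Beyond a Cut}

Call $k\in\{0,\dots,K-1\}$ \emph{regular} if $|kT_0-\tau_{j,i}|\ge4w_j$ for all $i,j\ge1$.

\begin{lemma}\label{lem:regular}
At least $K/2$ indices are regular.
\end{lemma}
\begin{proof}
Fix $j\ge1$. If $\tau_{j,i}$ rules out some index, then $iT_j/4\le\tau_{j,i}-4w_j<KT_0$, so $i<4KT_0/T_j$. Each such $i$ rules out at most $8w_j/T_0+1\le9w_j/T_0$ indices. In total, at most $36K\sum_{j\ge1}w_j/T_j\le K/2$ indices are ruled out.
\end{proof}

Fix a regular $k$ and put $t=kT_0$. Call $u_{j,i}$ \emph{old} if $\tau_{j,i}<t$ and \emph{new} if $\tau_{j,i}>t$. Every vector is one or the other, and we use the same words for the corresponding windows. The first new vector of level $0$ is $u^*:=u_{0,k+1}$.

For each $j\ge0$, let $t_j=\tau_{j,i}+w_j$, where $u_{j,i}$ is the first new vector of level $j$. Then $t_0=t+T_0$ and $t_j\le t+2T_j$. For $j\ge1$, regularity shows that all old windows of level $j$ end before $t$, and that
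\begin{equation}\label{eq:late}
 \text{the first new window of level $j$ starts no earlier than } t+2w_j\ge t+2T_{j-1}\ge t_{j-1}.
\end{equation}
Hence $t_0<t_1<\cdots$ and $t_j\to\infty$. We say that $(y,z)$ has \emph{level} $j$ if $t_j\le z<t_{j+1}$. It is a \emph{hit} if, in addition, $\norm{y-\gamma_j(z)}\le2\ell_j$.

\begin{lemma}\label{lem:hide}
Let $k$ be regular.
\begin{enumerate}
\item[(a)] On $\{z<t\}$, the function $F$ is determined by the old vectors.
\item[(b)] If $t\le z<t_0$, then $F(y,z)$ is determined by the old vectors and one inner product $v^Tu^*$, where $v$ depends only on $(y,z)$ and the old vectors.
\item[(c)] For each $j$ there is a smooth function $\bar F_j$ on $\{t_j\le z<t_{j+1}\}$, determined by the old vectors, such that $F$ and $\bar F_j$ have the same value and derivatives at every point of level $j$ that is not a hit.
\end{enumerate}
\end{lemma}
\begin{proof}
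A vector $u_{j,i}$ affects $c_j(z)$ only when $z>\tau_{j,i}-w_j$. For new vectors this threshold is at least $t$, which proves (a).

For (b), \eqref{eq:late} shows that for all $j\ge1$ we have $W_j=P_j$ and that $\gamma_j(z)$ involves only old vectors. Moreover $\gamma_0(z)=p+bu^*$, where $p$ involves only old vectors and $b$ depends only on $z$. Since $\norm{u^*}=1$,
\[
 \norm{y-\gamma_0(z)}^2=\norm{y-p}^2-2b\,(y-p)^Tu^*+b^2 .
\]
So we may take $v=y-p$.

For (c), let $t_j\le z<t_{j+1}$. By \eqref{eq:late}, no new window of level $i\ge j+2$ has started. For these $i$, the wall $W_i=P_i$ involves only old vectors. At level $j+1$, the first new opening phase has not started, so
\[
 W_{j+1}=(1-\mu)P_{j+1}+\mu P_j .
\]
Here $\mu$ is the closing parameter, extended by $0$ before the window and by $1$ during travel. The term $(1-\mu)P_{j+1}$ involves only old vectors, because $\gamma_{j+1}$ does not move until $\mu=1$.

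Define $\bar F_j$ by \eqref{eq:F}, with $W_0,\dots,W_j$ replaced by $0$ and $W_{j+1}$ replaced by $(1-\mu)P_{j+1}$. This function is smooth, since the only relevant jump, that of $A_{j+1}$, occurs where $\mu=1$ and cancels. By \eqref{eq:support}, $F=\bar F_j$ at all points of level $j$ that are not hits. These points form a relatively open subset of the slab, so the derivatives agree as well.
\end{proof}

The next lemma shows that a few linear measurements do not locate $u^*$.

\begin{lemma}\label{lem:ball}
Let $d\ge7$, let $u$ be uniform on the unit sphere of $\R^d$, and let $\hat u$ be computed from at most $d/4$ adaptively chosen inner products $v_l^Tu$. Then for $0<\rho\le1$,
\[
 \Prob(\norm{u-\hat u}\le\rho)\le2^{d/2}\rho^{3d/7}.
\]
\end{lemma}
\begin{proof}
By Gram--Schmidt and padding, we may assume that exactly $p=\lfloor d/4\rfloor$ orthonormal directions are used. Complete them to an orthonormal basis $v_1,\dots,v_d$ that depends only on the $p$ answers. Given the first $l$ coordinates $v_1^Tu,\dots,v_l^Tu$, the vector $u$ is uniform on the corresponding slice of the sphere. So the successive conditional laws of the coordinates are the same as for a fixed basis, and $(v_1^Tu,\dots,v_d^Tu)$ is uniform on the sphere. Its first $d-2$ coordinates are therefore uniform in the unit ball of $\R^{d-2}$.

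The event in question confines coordinates $p+1,\dots,d-2$ to a ball of radius $\rho$ whose center depends on the first $p$ coordinates. Let $\nu_l$ be the volume of the unit ball of $\R^l$. The probability is then at most $\nu_p\nu_{d-2-p}\,\rho^{d-2-p}/\nu_{d-2}$. A product of two unit balls lies in a ball of radius $\sqrt2$, so $\nu_p\nu_{d-2-p}\le2^{d/2}\nu_{d-2}$. Finally, $d-2-p\ge3d/4-2\ge3d/7$.
\end{proof}

\subsection{Counting Evaluations}

\begin{theorem}\label{thm:lower}
Let $n\ge8$ and $K\ge1$, and let $F$ be the random function \eqref{eq:F}. Suppose that an algorithm chooses at most $(n-1)K/16$ points with the value oracle, or at most $K/8$ points with the derivative oracle. Then the probability that one of its points satisfies $\norm{\nabla F}\le\epsilon_*$ is at most $1/10$.
\end{theorem}
\begin{proof}
By conditioning on the seed, we may assume that the algorithm is deterministic. Let $\alpha=d/4$ for the value oracle and $\alpha=1/2$ for the derivative oracle. The algorithm then chooses at most $\alpha K/4$ points. Let $\mathcal S$ be the event that one of them satisfies $\norm{\nabla F}\le\epsilon_*$.

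\emph{Step 1: many indices are regular and light.}
Call $k\in\{0,\dots,K-1\}$ \emph{light} for a run if, for every integer $s\ge1$, at most $\alpha s$ of the chosen points have $kT_0\le z<(k+s)T_0$. We count the other indices by the covering argument behind the Hardy--Littlewood maximal inequality.

Let $k_1$ be the smallest index that is not light, with witness $s_1$. Let $k_2$ be the smallest such index with $k_2\ge k_1+s_1$, with witness $s_2$, and so on. The intervals $[k_l,k_l+s_l)$ are disjoint and cover all indices that are not light. The $l$th interval accounts for more than $\alpha s_l$ points, so $\sum_ls_l\le K/4$. By Lemma~\ref{lem:regular}, every run has at least $K/4$ indices that are both regular and light. Hence
\[
 \frac K4\,\Prob(\mathcal S)\le\sum_{k\text{ regular}}\Prob(\mathcal S\text{ occurs and }k\text{ is light}).
\]
It suffices to bound each term by $1/40$. Fix a regular $k$.

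\emph{Step 2: a simulated run.}
Run the algorithm again with modified answers. Points with $z<t_0$ are answered using $F$, and points of level $j$ are answered using $\bar F_j$. Halt this run just before any point that would stop $k$ from being light.

Suppose that $\mathcal S$ occurs and that $k$ is light for the true run. By Lemma~\ref{lem:stat}, the true run contains a point with $z\ge T\ge t_0$ and $\norm{y-\gamma_0(z)}\le2\ell_0$. By \eqref{eq:nest}, this point is a hit. By Lemma~\ref{lem:hide}(c), the two runs choose the same points up to and including the first hit of the true run. The simulation is not halted before then, since $k$ is light for every initial segment of the true run. It therefore suffices to bound the probability that the simulated run contains a hit.

The simulated run has at most $\alpha$ points with $t\le z<t_0$. For the derivative oracle this means that it has none. By Lemma~\ref{lem:hide}, in both cases the entire simulated run is determined by the old vectors and at most $d/4$ adaptively chosen inner products with $u^*$. Its points of level $j$ lie in $t\le z<t+2T_{j+1}$, so there are at most $2\alpha T_{j+1}/T_0\le dT_{j+1}/2$ of them.

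\emph{Step 3: the probability of one hit.}
Fix $j$ and $l$. We claim that the $l$th point $(y,z)$ of level $j$ in the simulated run exists and is a hit with probability at most $q_j^d$.

Since $z\ge t_j$, the vector $8c_j(z)/\ell_{j+1}$ is a convex combination of two new vectors of level $j$. Let $u$ be the one with the larger weight, taking the later one in a tie. This choice depends only on $z$. The coefficient of $u$ in $\gamma_j(z)$ is at least $\ell_{j+1}/16$. A hit therefore confines $u$ to a ball of radius $32\ell_j/\ell_{j+1}$, whose center depends only on $(y,z)$ and the other vectors.

Let $j\ge1$. Condition on the old vectors and $u^*$. This fixes $(y,z)$ and the index of $u$, and leaves $u$ uniform in the unit ball and independent of the other vectors. The probability of a hit is at most $(32\ell_j/\ell_{j+1})^d=q_j^d$.

Let $j=0$, and put $\rho=32\ell_0/\ell_1\le1$. For a hit with $u\ne u^*$, we condition in the same way and apply Lemma~\ref{lem:ball} with no measurements. For a hit with $u=u^*$, we condition on all vectors except $u^*$. The center of the ball is then computed from at most $d/4$ inner products with $u^*$, so Lemma~\ref{lem:ball} applies again. (Take the center to be $0$ if the point does not exist or if $u\ne u^*$.) The two probabilities add up to at most $2\cdot2^{d/2}\rho^{3d/7}\le q_0^d$. This proves the claim.

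\emph{Step 4: summation.}
For $d\ge7$ and $q\le1/2$ we have $dq^d\le7q^7$. By Steps 2 and 3 and Lemma~\ref{lem:scales}(d), the simulated run contains a hit with probability at most
\[
 \sum_{j\ge0}\frac{d\,T_{j+1}}{2}\,q_j^d\le\frac72\sum_{j\ge0}T_{j+1}q_j^7\le\frac1{40}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:smooth}
There is an absolute constant $c>0$ such that the following holds whenever $n\ge8$, $L,\Delta>0$ and $0<\epsilon^2\le cL\Delta$. Suppose that an algorithm chooses at most $c\,nL\Delta\epsilon^{-2}$ points with the value oracle, or at most $c\,L\Delta\epsilon^{-2}$ points with the derivative oracle. Then there is a $C^\infty$ function $f:\R^n\to\R$, with $L$-Lipschitz gradient and $f(0)-\inf f\le\Delta$, on which it finds a point with $\norm{\nabla f}\le\epsilon$ with probability at most $1/10$.
\end{corollary}
\begin{proof}
Take
\[
 f(x)=\frac{L\sigma^2}{L_*}F(x/\sigma),\qquad \sigma=\frac{L_*\epsilon}{L\epsilon_*},\qquad K=\Bigl\lfloor\frac{\epsilon_*^2L\Delta}{2T_0L_*\epsilon^2}\Bigr\rfloor .
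\]
If $c$ is small, then $K\ge1$. Lemma~\ref{lem:smooth} gives the required smoothness and gap, and $\nabla f(x)=(\epsilon/\epsilon_*)\nabla F(x/\sigma)$. Theorem~\ref{thm:lower} bounds the success probability on average over $F$, so the bound holds for some realization.
\end{proof}

Gradient descent attains the second bound up to a constant factor, and finite-difference methods attain the first.

\section{Adaptation to Regularized Nonlinear Least-Squares}\label{sec:ls}

Fix $L_J,\Delta,J_{\max}>0$ and $L_h\ge0$. Let $\mathcal P_n$ be the class of problems \eqref{eq:prob} on $\R^n$, with any $m$ and a starting point $x_0$, such that:
\begin{itemize}
\item $h$ satisfies Assumption~\ref{ass:h}, and $\Phi(x_0)-\hlow\le\Delta$;
\item $J$ is $L_J$-Lipschitz on $\R^n$, and $\norm{J(x)}\le J_{\max}$ whenever $\Phi(x)\le\Phi(x_0)$.
\end{itemize}
Algorithms may know $h$, $x_0$ and all the constants, and they access $r$ through the value oracle. Let $N_n(\epsilon)$ be the least $N$ for which some algorithm, on every problem in $\mathcal P_n$, has an $\epsilon$-critical point among its first $N$ points with probability at least $1/2$.

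\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Suppose $J_{\max}^2\ge2L_J\sqrt{2\Delta}$. Then there is an $\epsilon_0>0$, independent of $n$, such that for all $n\ge8$ and $0<\epsilon\le\epsilon_0$,
\[
 c\,\frac{nL_J\Delta^{3/2}}{\epsilon^2}\le N_n(\epsilon)\le C\,\frac{nL_J\Delta^{3/2}}{\epsilon^2}.
\]
The upper bound is attained by Algorithm~\ref{alg:lm}, and it holds for every $n\ge1$ and every $J_{\max}$. The lower bound holds as soon as $\epsilon^2\le cL_J\Delta^{3/2}$, already for problems with $h=0$ and $m=1$.
\end{theorem}
\begin{proof}
For the upper bound, apply Theorem~\ref{thm:upper} with $r_{\max}=\infty$, $R=2\sqrt{2\Delta}$, $\delta_0=1$ and any fixed $\lambda_0\le4L_JR$. The terms $\kappa/\epsilon$ and $\log_2(2\bar\lambda/\lambda_0)$ do not depend on $n$, and the leading term dominates them for small $\epsilon$.

For the lower bound, take $h=0$, $m=1$, $x_0=0$ and $r_0=\sqrt{2\Delta}$. Define
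\[
 r(x)=r_0+\frac{L_J\sigma^2}{L_*}F(x/\sigma),\qquad
 \sigma=\frac{2L_*\epsilon}{\epsilon_*r_0L_J},\qquad
 K=\Bigl\lfloor\frac{\epsilon_*^2L_Jr_0^3}{16T_0L_*\epsilon^2}\Bigr\rfloor .
\]
If $c$ is small, then $K\ge1$. By Lemma~\ref{lem:smooth}, $\nabla r$ is $L_J$-Lipschitz, $\Phi(0)=\Delta$, and
\[
 r\ge r_0-2KT_0L_J\sigma^2/L_*\ge r_0/2 .
\]
A nonnegative function with $L_J$-Lipschitz gradient satisfies $\norm{\nabla r}^2\le2L_Jr$. Where $\Phi(x)\le\Phi(0)$, this is at most $2L_Jr_0\le J_{\max}^2$. Thus the problem belongs to $\mathcal P_n$. Moreover,
\[
 \Psi_1(x)=r(x)\norm{\nabla r(x)}\ge\frac{r_0}{2}\cdot\frac{L_J\sigma}{L_*}\norm{\nabla F(x/\sigma)}=\frac{\epsilon}{\epsilon_*}\norm{\nabla F(x/\sigma)} .
\]
So $\norm{\nabla F(x/\sigma)}\le\epsilon_*$ at every $\epsilon$-critical point $x$. An evaluation of $r$ is equivalent to an evaluation of $F$, and Theorem~\ref{thm:lower} gives $N_n(\epsilon)>(n-1)K/16$. This is at least $c\,nL_J\Delta^{3/2}\epsilon^{-2}$ for a suitable absolute $c$.
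\end{proof}

\begin{remark}
Theorem~\ref{thm:main} concerns the whole class $\mathcal P_n$, and a particular regularizer may make the problem easier. For example, if $h$ is the indicator function of a cube and $n$ is fixed, the methods of \cite{Vav,BM} improve the exponent of $\epsilon^{-1}$.
\end{remark}

\section{Conclusions and Future Work}

For $n\ge8$, we have determined the evaluation complexity of black-box regularized least-squares problems up to an absolute constant. The $\bigO(n^7\epsilon^{-2})$ bound of \cite{LLR} can be lowered to $\bigO(nL_J\Delta^{3/2}\epsilon^{-2})$, and no algorithm can lower it further, even in fixed dimension and with randomization.

The dimensions $3\le n\le7$ remain open. Our threshold comes from Lemma~\ref{lem:scales}(d), and we do not expect it to be sharp. The constant in the lower bound is extremely small, and we have not tried to optimize it. Finally, our upper bound relies on finite differences and exact evaluations. We do not know whether a deterministic interpolation method that samples at the trust-region radius, as DFO-LSR does, can attain the optimal rate.

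\end{document}
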